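\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[On locatable defects and stiffness]{On locatable defects and the stiffness of planar spin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In \cite{pavlov}, Pavlov proved uniqueness of equilibrium states by joining two phases at a variable time which can be read off from the result, so that the entropy of the junction outweighs its cost. We apply this idea to point defects in classical spin systems on $\Z^2$ with a smooth finite-range interaction and a compact symmetry group. No ferromagnetic or other positivity assumption is made.

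For a circle symmetry, we prove the Kosterlitz--Thouless bound with its predicted constant: the stiffness matrix $K$ of an ergodic Gibbs state either vanishes or satisfies $\sqrt{\det K}\ge 2/\pi$. For a semisimple symmetry, nonzero stiffness would produce locatable defects of bounded cost. We deduce that correlations of charged observables decay faster than any power at every positive temperature.

As examples, the stiffness of the XY model jumps from $0$ to at least $2/\pi$ at its critical point, and every finite-range $O(N)$ ferromagnet with $N\ge3$ has exponentially decaying spin correlations.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A continuous symmetry of a planar lattice system cannot be broken at positive temperature, and one would like to know how much order survives. Two quantities are used to measure this.

The first is the rate at which a boundary condition is forgotten. Let $G$ be a compact connected Lie group of symmetries, and write $\Lambda_r=[-r,r]^2$. For $h\in G$, let $\Delta_{r,R}(h)$ be the largest amount, over all boundary conditions on $\Lambda_R$, by which $h$ changes the expectation of a function of the spins in $\Lambda_r$ bounded by $1$.

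The second is the stiffness, or helicity modulus \cite{FBJ}, of a Gibbs state along a circle subgroup. Informally, it is the matrix $K$ such that turning each boundary spin of a large square through the angle $p\cdot x$ raises the mean free energy per site by $\frac12p\cdot Kp$, to second order in $p$ and in units of the temperature. Formal definitions are in Section~\ref{defs}. The classical result can be put as follows.

\begin{theorem}[\cite{DS,MS,ISV}]\label{MW}
For every spin system with symmetry group $G$, there are $a,C>0$ so that $\Delta_{r,R}(h)\le C(r/R)^a$ for all $h\in G$ and $1\le r\le R$. In particular, every Gibbs state is $G$-invariant.
\end{theorem}

The exponent obtained in this way tends to $0$ with the temperature. Two predictions from the 1970s go much further. Kosterlitz and Thouless \cite{KT} compared the free energy $\pi K\ln L$ of a vortex in a square of side $L$ with the entropy $2\ln L$ of its position. Their conclusion, in the form given by Nelson and Kosterlitz \cite{NK}, is that the stiffness can never lie strictly between $0$ and $2/\pi$. Polyakov \cite{polyakov} predicted that a non-abelian symmetry leaves no algebraic order at all, and that correlations decay exponentially at every temperature.

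Our main results establish the first prediction, and the absence of algebraic order in the second, for arbitrary smooth finite-range interactions.

\begin{theorem}\label{mainthm}
If $K$ is the stiffness of an ergodic Gibbs state of a spin system along a circle subgroup, then either $K=0$ or $\sqrt{\det K}\ge 2/\pi$.
\end{theorem}

\begin{theorem}\label{mainthm2}
For every spin system with symmetry group $G$ and every $a>0$, there is $C_a$ so that $\Delta_{r,R}(h)\le C_a(r/R)^a$ for all $h$ in the commutator subgroup $[G,G]$ and all $1\le r\le R$.
\end{theorem}

\begin{remark}
By Theorem~\ref{mainthm2}, in every Gibbs state, a bounded local observable with zero average over $[G,G]$ decorrelates faster than any power from distant bounded observables.
\end{remark}

We also show that vanishing stiffness forces rapid decay (Proposition~\ref{zero}). With Theorem~\ref{mainthm}, this gives a dichotomy for abelian symmetries.

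\begin{corollary}\label{dichotomy}
For each circle subgroup of $G$, either the estimate of Theorem~\ref{mainthm2} holds for all of its elements, or some ergodic Gibbs state has $\sqrt{\det K}\ge2/\pi$ along it.
\end{corollary}

For ferromagnets more can be said. The nearest-neighbor XY model has a unique translation-invariant Gibbs state \cite{BFL}. There is $\beta_c\in(0,\infty)$ so that its two-point function decays exponentially if and only if $\beta<\beta_c$ (\cite{FS}; see \cite{vEL} for this formulation). By lattice symmetry its stiffness is a scalar $K(\beta)$.

\begin{corollary}\label{XYcor}
In the XY model, $K(\beta)=0$ for $\beta<\beta_c$, and $K(\beta)\ge2/\pi$ for $\beta\ge\beta_c$.
\end{corollary}

\begin{corollary}\label{ONcor}
For $N\ge3$, every finite-range $O(N)$ ferromagnet (Example~\ref{ferro}), at any positive temperature, has constants $C,c>0$ so that $0\le\langle s_x\cdot s_y\rangle\le Ce^{-c|x-y|}$ on every sufficiently large torus.
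\end{corollary}

The closest earlier results on the jump are due to Chayes and to Lammers. Chayes \cite{chayes} proved that a stiffness of the XY model, defined by reversing a boundary condition, is discontinuous. Lammers \cite{lammers} proved a gap for the effective temperature of a class of integer height functions. Both use correlation inequalities, and neither identifies the constant. Falco \cite{falco} constructed the transition line of the dilute lattice Coulomb gas by renormalization. For the one-dimensional analogue of the jump, see \cite{SS,ACCN} and the recent preprint \cite{bhattacharya}. For Polyakov's prediction, see the survey \cite{PS}; Kupiainen \cite{kupiainen} proved exponential decay when $N$ is large in terms of a suitably rescaled temperature.

\begin{remark}
We have an unconfirmed recollection that OpenAI announced results in 2026 on the critical nearest-neighbor XY model and on exponential decay for the nearest-neighbor $O(N)$ model, the latter possibly also using non-commuting twists. We claim no priority for these two special cases or for that device, and nothing below relies on them. We know of no earlier version of Theorem~\ref{mainthm} or \ref{mainthm2} for general interactions.
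\end{remark}

\begin{remark}
We prove only the lower bound on the jump. Equality is expected for the XY model at $\beta_c$, but not for every system, since some have first-order transitions \cite{vES}. Our stiffness is computed with boundary values drawn from the Gibbs state, and we do not prove that it agrees with the other definitions in use. The constants in Theorem~\ref{mainthm2} and Corollary~\ref{ONcor} are not effective.
\end{remark}

Our method comes from \cite{pavlov}. There, orbit segments from two equilibrium states are joined at one of about $n$ times, at a cost of $o(\ln n)$. The maximal ergodic theorem shows that the time of the junction can be recovered, and so the resulting entropy $\ln n$ is really gained, which is impossible. The general principle is that a defect which can be located must cost at least the entropy of its position. A related rigorous use of energy against entropy appears in \cite{SS}.

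The difficulty in the plane is that thermal fluctuations already contain many small vortices, so it is unclear how to locate an inserted one. We use the convergence of the finite-volume stiffness. As in stochastic homogenization \cite{AKM}, its failure to be additive controls a fluctuation: the drop in stiffness between two scales is the variance of a coarse-grained current, given the boundary spins. At large scales, this current is therefore almost determined by the boundary. Moving a vortex changes it by an amount proportional to $K$ times the displacement, and so the position can be read off one digit at a time. The chain rule for entropy takes the place of the maximal ergodic theorem in combining the scales. In the non-abelian case even a smooth bump changes the current, and a bump has bounded cost.

Section~\ref{defs} gives definitions. Section~\ref{scale} describes how the free energy and its derivatives behave under changes of scale. The main theorems are proved in Section~\ref{proofs}, and the ferromagnetic examples are treated in Section~\ref{examples}.

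\section{Definitions}\label{defs}

A \textbf{plaquette} is a unit square with corners in $\Z^2$. The inverse temperature is absorbed into the interaction throughout.

\begin{definition}
A \textbf{spin system} consists of a compact metric space $\Omega$, a Borel probability measure $\lambda$ on $\Omega$, and a continuous function $\Phi:\Omega^4\to\R$. For a configuration $s\in\Omega^{\Z^2}$ and a plaquette $P$, we write $\Phi_P(s)$ for the value of $\Phi$ on the four spins of $P$.
\end{definition}

\begin{definition}
A compact connected Lie group $G$ is a \textbf{symmetry group} if it acts continuously on $\Omega$ preserving $\lambda$, its diagonal action preserves $\Phi$, and the derivatives of $\Phi(h_1s_1,\dots,h_4s_4)$ in $(h_1,\dots,h_4)$ up to order three exist and are jointly continuous in all variables.
\end{definition}

Any periodic finite-range interaction with the same regularity takes this form after sites are grouped into blocks. We regard $G$ as a group of matrices, with Lie algebra $\mathfrak g$.

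\begin{definition}
A \textbf{region} $U$ is a finite union of plaquettes, and $|U|$ is their number. A site is \textbf{interior} to $U$ if its four plaquettes lie in $U$. The \textbf{free energy} of $U$ is
\[
F_U(s)=-\ln\int\exp\Big(-\sum_{P\subset U}\Phi_P(s)\Big)\prod_{x\text{ interior}}\lambda(ds_x).
\]
We write $\mu_U^s$ for the corresponding probability measure, in which all other spins are fixed by $s$.
\end{definition}

The function $F_U$ depends only on the spins on $\partial U$, is $G$-invariant, and has the same smoothness as $\Phi$.

\begin{definition}
A \textbf{Gibbs state} is a probability measure $\mu$ whose conditional law on the interior of each region $U$, given the other spins, is $\mu_U^s$. It has \textbf{period} $\ell$ if it is invariant under $\ell\Z^2$, and it is \textbf{ergodic} if it is invariant and ergodic under $\Z^2$.
\end{definition}

We use the standard fact that the ergodic components under $\ell\Z^2$ of a Gibbs state of period $\ell$ are Gibbs states (\cite{georgii}, Chapter 14).

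\begin{definition}
For integers $1\le r\le R$ and $h\in G$, set
\[
\Delta_{r,R}(h)=\sup_{s,\psi}\big|\mu^s_{\Lambda_R}(\psi\circ h)-\mu^s_{\Lambda_R}(\psi)\big|,
\]
where $\psi$ ranges over measurable functions of the spins in $\Lambda_r$ with $|\psi|\le1$.
\end{definition}

Clearly $\Delta_{r,R}(hh')\le\Delta_{r,R}(h)+\Delta_{r,R}(h')$. Also, $\Delta_{r,R}$ is invariant under conjugation, since $\mu_U^{hs}(\psi)=\mu_U^s(\psi\circ h)$.

A \textbf{field} is a map $g:\Z^2\to G$, and it acts on configurations by $(gs)_x=g(x)s_x$.

\begin{definition}
Let $B$ be a square with lower left corner $y$. For $A=(A_1,A_2)\in\mathfrak g^2$, let $e^A$ be the field $x\mapsto\exp((x_1-y_1)A_1+(x_2-y_2)A_2)$. The \textbf{current} and the \textbf{response} of $B$ are
\[
J_B(s)[A]=\frac{d}{dt}\Big|_{t=0}F_B(e^{tA}s),\qquad
Q_B(s)[A,A']=\frac{d}{dt}\Big|_{t=0}J_B(e^{tA'}s)[A].
\]
\end{definition}

These are linear and bilinear respectively. For $h\in G$, invariance of $F_B$ gives
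\begin{equation}\label{equiv}
J_B(hs)[A]=J_B(s)[\Ad_h^{-1}A],\qquad Q_B(hs)[A,A']=Q_B(s)[\Ad_h^{-1}A,\Ad_h^{-1}A'].
\end{equation}

A \textbf{circle subgroup} is specified by an element $X\in\mathfrak g$ with $\exp(2\pi X)=1$. Once $X$ is fixed, we restrict to $A=(p_1X,p_2X)$ with $p\in\R^2$. When written without square brackets, $J_B$ then denotes a vector in $\R^2$ and $Q_B$ a symmetric $2\times2$ matrix. For a symmetric matrix $S$ we write $S(p)=p\cdot Sp$, and we order such matrices as quadratic forms.

\begin{definition}
For a Gibbs state $\mu$, let $k^\mu_L=L^{-2}\mu(Q_{[0,L]^2})$. If $\mu$ is periodic, its \textbf{stiffness} along $X$ is $K^\mu=\lim k_L^\mu$, as $L\to\infty$ through the periods of $\mu$.
\end{definition}

The limit exists by Lemma~\ref{exists}. We often omit the superscript.

\begin{definition}
At scale $\ell$, a \textbf{cell} is a square $b=y_b+[0,\ell]^2$ with $y_b\in\ell\Z^2$, and the \textbf{skeleton} is the set of sites on the boundaries of cells. Let $\mu$ be a Gibbs state, and let $g$ be a field equal to $1$ outside a finite set. The \textbf{cost} $\Ent_\ell(g)$ is the relative entropy of the law of $gs$ with respect to the law of $s$, where $s$ has law $\mu$ and both are restricted to the skeleton.
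\end{definition}

\section{Behavior under changes of scale}\label{scale}

Fix a spin system and a circle subgroup with generator $X$. All constants may depend on these.

\begin{lemma}\label{divide}
Let a region $U$ be divided into regions $U_i$, let $f:\Z^2\to\R$, and let primes denote derivatives at $t=0$ of $F(e^{tfX}s)$. Then
\[
F_U'=\mu_U^s\Big(\sum_iF_{U_i}'\Big),\qquad
F_U''=\mu_U^s\Big(\sum_iF_{U_i}''\Big)-\Var_{\mu_U^s}\Big(\sum_iF_{U_i}'\Big).
\]
Moreover, there is $C_0$ so that $F_U''\le C_0\delta^2|U|$ whenever $f$ varies by at most $\delta$ on each plaquette of $U$.
\end{lemma}

\begin{proof}
Since $G$ preserves $\lambda$, we may rotate the variables of integration, and so
\[
e^{-F_U(e^{tfX}s)}=\int\exp\Big(-\sum_iF_{U_i}(e^{tfX}s)\Big)\prod_{x\text{ interior to }U}\lambda(ds_x).
\]
Differentiating twice gives both identities. For the last claim, divide $U$ into plaquettes. Subtracting a constant from $f$ does not change $\Phi_P(e^{tfX}s)$, so $\Phi_P''\le C_0\delta^2$.
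\end{proof}

For a square $B$ and $f(x)=p\cdot x$, we have $F_B'=p\cdot J_B$ and $F_B''=Q_B(p)$.

The next lemma is a coarse-grained form of the argument in \cite{ISV}. Call a function \textbf{charged} if its average over every orbit of $\{e^{tX}\}$ is zero.

\begin{lemma}\label{annulus}
Suppose that $Q_b(e_1),Q_b(e_2)\le\epsilon\ell^2$ for all configurations and all cells at scale $\ell$, where $\epsilon>0$. Let $r$ be a multiple of $\ell$, and put $\eta=12\epsilon+4C_0\ell/r$. If $\varphi$ is a bounded charged function of the spins in $\Lambda_r$, then $s\mapsto\mu^s_{\Lambda_{2r}}(\varphi)$ is charged and is bounded by $(1-e^{-5\eta})\|\varphi\|_\infty$.
\end{lemma}

\begin{proof}
The new function is charged because $\mu_{\Lambda_{2r}}^{hs}(\varphi)=\mu_{\Lambda_{2r}}^s(\varphi\circ h)$.

Let $U$ be the annulus between $\Lambda_r$ and $\Lambda_{2r}$, and let $f(x)=2-|x|_\infty/r$. For any configuration $\sigma$, the function $w(t)=F_U(e^{tfX}\sigma)$ is the free energy with the inner boundary turned through the angle $t$, so it has period $2\pi$. On each cell of $U$ other than the $4r/\ell$ diagonal cells, $f$ is affine with gradient $\pm e_i/r$. Since $|U|=12r^2$, Lemma~\ref{divide} gives $w''\le\eta$ everywhere. Expanding about a minimum, we get $\max w-\min w\le\pi^2\eta/2\le5\eta$.

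Under $\mu^s_{\Lambda_{2r}}$, the spins in $\Lambda_r$ have a density $u$ proportional to $e^{-F_U}$ times an invariant function. Thus $u\ge e^{-5\eta}\bar u$, where $\bar u$ is the average of $u$ over orbits. Since $\int\varphi\bar u=0$,
\[
\Big|\int\varphi u\Big|=\Big|\int\varphi\,(u-e^{-5\eta}\bar u)\Big|\le(1-e^{-5\eta})\|\varphi\|_\infty.\qedhere
\]
\end{proof}

The hypothesis always holds with $\ell=1$ and $\epsilon=C_0$. Iterating the lemma from $\varphi=\psi\circ e^{tX}-\psi$ then proves Theorem~\ref{MW} for circle subgroups. The general case follows, since every element of $G$ is conjugate into a maximal torus. From now on we use the $G$-invariance of Gibbs states freely.

\begin{lemma}\label{cost}
For every Gibbs state $\mu$, we have $\Ent_\ell(g)=\sum_b\mu(F_b\circ g-F_b)$, where the sum is over cells.
\end{lemma}

\begin{proof}
Take a square made of cells whose interior contains every site where $g\ne1$. Given the spins off its interior, the skeleton spins inside it have density proportional to $\exp(-\sum_bF_b)$. The field $g$ preserves the product measure. So the density of the law of $gs$ with respect to that of $s$, evaluated at $gs$, is $\exp\sum_b(F_b(gs)-F_b(s))$.
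\end{proof}

For a function $\vartheta$ with values in $\R$ or $\R/2\pi\Z$, we write $\Ent_\ell(\vartheta)$ for $\Ent_\ell(e^{\vartheta X})$.

\begin{lemma}\label{taylor}
Let $b$ be a cell, $y=y_b$, and $\delta\le1$.

(a) If $\mu$ has period $\ell$, and $|\nabla\vartheta|\le\delta$ and $|\nabla^2\vartheta|\le\delta^2$ on $b$, then
\[
\mu\big(F_b\circ e^{\vartheta X}+F_b\circ e^{-\vartheta X}-2F_b\big)=\int_bk_\ell(\nabla\vartheta)+O_\ell(\delta^3).
\]

(b) If $g:b\to G$ satisfies $|\nabla g|\le\delta$ and $|\nabla^2g|\le\delta^2$, then for fixed $A$, uniformly in $s$,
\[
J_b(gs)[A]=J_b(s)[\Ad_{g(y)}^{-1}A]+Q_b(s)[\Ad_{g(y)}^{-1}A,\,g^{-1}\nabla g(y)]+O_\ell(\delta^2).
\]
\end{lemma}

\begin{proof}
We may assume that $\delta\ell$ is small. For (a), lift $\vartheta$ to a real function on $b$ and subtract $\vartheta(y)$. The result is $p\cdot(x-y)+O_\ell(\delta^2)$, where $p=\nabla\vartheta(y)$. In Taylor's formula the first-order terms cancel, leaving $Q_b(p)+O_\ell(\delta^3)$, and $\mu(Q_b(p))=\ell^2k_\ell(p)$.

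For (b), write $g(x)=g(y)e^{u(x)}$, where $u(x)=(x-y)\cdot g^{-1}\nabla g(y)+O_\ell(\delta^2)$. Remove $g(y)$ by (\ref{equiv}), and expand to first order in $u$.
\end{proof}

\begin{lemma}\label{exists}
The stiffness of a periodic Gibbs state exists, is nonnegative, and is the same for all of its translates. If $\ell$ is a period and $\ell$ divides $L$, then $K\le k_L\le k_\ell$.
\end{lemma}

\begin{proof}
Let $\ell$ be a period of $\mu$. Lemma~\ref{divide} gives $k_L\le k_\ell$ when $\ell$ divides $L$. A square of side $L$ in any position can be divided into cells and $O(\ell L)$ plaquettes. Hence $\limsup_Lk_L^{\mu'}(p)\le k_\ell^\mu(p)$ for every translate $\mu'$ of $\mu$. It follows that $k_L^\mu(p)$ converges along the periods to its infimum over them, and that translates have the same limit.

It remains to show that $k_\ell\ge0$. Let $\phi$ be smooth with compact support, and let $\vartheta=\phi(\cdot/r)$. By Lemmas~\ref{cost} and \ref{taylor}(a), the nonnegative number $\Ent_\ell(\vartheta)+\Ent_\ell(-\vartheta)$ tends to $\int k_\ell(\nabla\phi)$ as $r\to\infty$. Taking $\phi(y)=t^{-1}\phi_0(y)\sin(t\,p\cdot y)$ and letting $t\to\infty$ gives $k_\ell(p)\ge0$.
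\end{proof}

The next two lemmas allow us to locate defects. For a square $B$ of side $L$ made of cells, define
\[
Y_B=\frac1L\Big(\sum_{b\subset B}J_b-J_B\Big)\in\R^2.
\]
If $\mu$ has period $\ell$, integrating Lemma~\ref{divide} gives
\begin{equation}\label{defect}
\mu\big((p\cdot Y_B)^2\big)=k_\ell(p)-k_L(p).
\end{equation}

\begin{lemma}\label{goodscale}
Let $K$ be the stiffness of an ergodic Gibbs state, and let $\epsilon>0$. There are a scale $\ell$ and a Gibbs state $\nu$, invariant and ergodic under $\ell\Z^2$, so that $K\le k_\ell^\nu\le K+\epsilon I$ and $\nu(|Y_B|^2)\le\epsilon$ for every square $B$ made of cells.
\end{lemma}

\begin{proof}
Call the given state $\mu$, and choose $\ell$ with $\operatorname{tr}(k_\ell^\mu-K)\le\epsilon$. Under $\ell\Z^2$, the state $\mu$ has finitely many ergodic components, which are translates of one another. By Lemma~\ref{exists} they have a common stiffness, and it equals $K$ because their average is $\mu$. At least one of them, say $\nu$, has $\operatorname{tr}(k_\ell^\nu-K)\le\epsilon$. Now use $K\le k_L^\nu\le k_\ell^\nu$ and (\ref{defect}).
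\end{proof}

For such a state $\nu$, write $k_\ell[A,A']=\ell^{-2}\nu(Q_b[A,A'])$. By (\ref{equiv}), this bilinear form is $\Ad$-invariant.

\begin{lemma}\label{response}
Let $\nu$ be a Gibbs state which is invariant and ergodic under $\ell\Z^2$, and fix $A\in\mathfrak g^2$ and $C>0$. Let $B$ be a square of side $L$ made of cells, and let $z\in B$. Let $g:B\to G$ be smooth away from $z$, with $|\nabla^ig(y)|\le C|y-z|^{-i}$ for $i=1,2$. Then
\[
\frac1L\sum_{b\subset B}\Big(J_b(gs)[A]-J_b(s)[\Ad_{g(y_b)}^{-1}A]\Big)-\frac1L\int_Bk_\ell[A,(\nabla g)g^{-1}]
\]
tends to $0$ in $L^1(\nu)$ as $L\to\infty$, uniformly in $B$, $z$ and $g$.
\end{lemma}

\begin{proof}
Put $\rho=|y-z|$ and $a=(\Ad_g^{-1}A)\otimes(g^{-1}\nabla g)$. Then $|a|=O(\rho^{-1})$ and $|\nabla a|=O(\rho^{-2})$. Cells within a bounded distance of $z$ contribute $O(1)$ to the sum, and we omit them. By Lemma~\ref{taylor}(b), the rest of the sum is $\sum_bQ_b(s)[a(y_b)]+O(\ln L)$.

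Fix $\eta>0$. By the mean ergodic theorem, there is $m$ so that the average of $Q_b$ over an $m\times m$ array of cells is within $\eta$ of its mean in $L^1(\nu)$. Group the cells of $B$ into such arrays. The leftover cells along $\partial B$ and the arrays near $z$ contribute $O_m(\ln L)$. Replacing $a$ by one of its values on each remaining array also costs $O_m(\ln L)$. Since $\sum_b\rho(y_b)^{-1}=O(L)$, we obtain
\[
\Big\|\sum_bQ_b[a(y_b)]-\int_Bk_\ell[a]\Big\|_{L^1(\nu)}\le O(\eta L)+O_m(\ln L),
\]
where the first constant does not depend on $m$. Finally, $k_\ell[a]=k_\ell[A,(\nabla g)g^{-1}]$ by invariance. Divide by $L$, and let $L\to\infty$ and then $\eta\to0$.
\end{proof}

We end this section by passing from Gibbs states to arbitrary boundary conditions.

\begin{proposition}\label{zero}
Suppose that every ergodic Gibbs state has zero stiffness along $X$. Then for every $a>0$ there is $C_a$ so that $\Delta_{r,R}(e^{tX})\le C_a(r/R)^a$ for all $t$ and all $1\le r\le R$.
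\end{proposition}

\begin{proof}
We first show that for every $\epsilon>0$, the hypothesis of Lemma~\ref{annulus} holds at some scale. By Lemma~\ref{divide}, a uniform bound on $\ell^{-2}Q_b(e_i)$ passes from $\ell$ to its multiples, so we may treat each $i$ separately.

Suppose instead that for every $n$, some configuration $s^n$ has $Q_{[0,n]^2}(e_i)>\epsilon n^2$. Let $\mu_n=\mu^{s^n}_{[0,n]^2}$, and let $\mu$ be a weak limit point of the averages of the shifts of $\mu_n$ by sites of $[0,n)^2$. Then $\mu$ is a translation-invariant Gibbs state.

Fix $L$. Divide $[0,n]^2$ into the squares of a translate of the grid $L\Z^2$ and $O(Ln)$ plaquettes. Apply Lemma~\ref{divide}, and average over the $L^2$ translates of the grid. This gives
\[
\epsilon n^2\le L^{-2}\sum_B\mu_n(Q_B(e_i))+O(Ln),
\]
where $B$ ranges over all squares of side $L$ in $[0,n]^2$. Hence $k_L^\mu(e_i)\ge\epsilon$ for every $L$. By monotone convergence along $L=2^j$, some ergodic component of $\mu$ has nonzero stiffness, a contradiction.

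Given $a$, we can now choose $\epsilon$, $\ell$ and $r_*$ so that the factor $1-e^{-5\eta}$ in Lemma~\ref{annulus} is at most $2^{-a}$ at all radii beyond $r_*$. Let $r_0$ be the least multiple of $\ell$ which is at least $\max(r,r_*)$, so that $r_0=O(r)$. If $R<r_0$, the estimate is trivial. Otherwise, apply the lemma $\lfloor\log_2(R/r_0)\rfloor$ times, starting from $\varphi=\psi\circ e^{tX}-\psi$.
\end{proof}

\section{Proofs of Theorems~\ref{mainthm} and \ref{mainthm2}}\label{proofs}

Both proofs use the following entropy form of the counting argument in \cite{pavlov}.

\begin{lemma}\label{count}
Let $D$ be a finite set, and for each $\omega\in D^m$ let $g^\omega$ be a field equal to $1$ outside a finite set. Choose $\omega$ uniformly, choose $s$ independently from a Gibbs state, and let $s'$ be the restriction of $g^\omega s$ to the skeleton at scale $\ell$. Suppose that for at least $m'$ indices $j$, the digit $\omega_j$ can be guessed from $s'$ and $\omega_1,\dots,\omega_{j-1}$ with probability at least $q$. Then
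\[
\mathbb E\,\Ent_\ell(g^\omega)\ge m'(q\ln|D|-\ln2).
\]
\end{lemma}

\begin{proof}
The left side is the mutual information $I(\omega;s')$ plus the relative entropy of the law of $s'$ with respect to that of the original skeleton spins. So it is at least $I(\omega;s')$. By the chain rule,
\[
I(\omega;s')=\sum_j\big(\ln|D|-H(\omega_j\mid s',\omega_1,\dots,\omega_{j-1})\big).
\]
Every term is nonnegative. For each of the $m'$ indices, Fano's inequality bounds the conditional entropy by $\ln2+(1-q)\ln|D|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Assume that $K\ne0$, and write $x^\perp=(x_2,-x_1)$. If $K$ is invertible, let $V=\R^2$. Otherwise, let $V$ be a coordinate axis on which $x\mapsto Kx^\perp$ is injective. In both cases there is $c>0$ with $|Kx^\perp|\ge c|x|_\infty$ on $V$. Fix a symmetric matrix $K'$ with $K'-K$ positive definite. We will show that
\begin{equation}\label{goal}
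\pi\sqrt{\det K'}\ge\dim V.
\end{equation}
Letting $K'\to K$ then shows that $K$ is invertible, so that $\dim V=2$, and the theorem follows. In this proof, $C$ denotes constants depending only on $K'$.

Fix $q\in(0,1)$ and a multiple $M\ge8$ of $4$. Let $\epsilon>0$ be small in terms of $K$, $K'$, $q$ and $M$, and take $\ell$ and $\nu$ from Lemma~\ref{goodscale}. In particular $k_\ell\le K'$. All costs and probabilities below refer to $\nu$.

\smallskip
\emph{Construction of the fields.} Let $\alpha(y)=\arg(K'^{-1/2}y)\in\R/2\pi\Z$. Then $K'(\nabla\alpha)=|K'^{-1/2}y|^{-2}$, and so
\begin{equation}\label{energy}
\int_{\Lambda_{r'}\setminus\Lambda_r}K'(\nabla\alpha)=2\pi\sqrt{\det K'}\,\ln(r'/r)\qquad(0<r<r').
\end{equation}
Fix a smooth $\chi:\R^2\to[0,1]$ which is $1$ on $\Lambda_{1/2}$ and $0$ outside $\Lambda_{3/4}$. For $d\in\Lambda_{1/4}$, put $\alpha_d(y)=\alpha(y-\chi(y)d)$. This function is smooth except at $d$. It equals $\alpha(y-d)$ on $\Lambda_{1/2}$, and it equals $\alpha$ near $\partial\Lambda_1$.

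Our digits are the elements of $D=V\cap M^{-1}\Z^2\cap\Lambda_{1/4}$, so $|D|\ge(M/2)^{\dim V}$. Let $n$ be large, and put $r_j=\ell M^{n-j}$. Given $x_0\in\ell\Z^2$ and digits $d_1,\dots,d_n$, define
\[
x_j=x_{j-1}+r_{j-1}d_j,\qquad B_j=x_j+\Lambda_{r_j}.
\]
Each $B_j$ is made of cells and, for $j\ge1$, lies inside $x_{j-1}+\Lambda_{r_{j-1}/2}$. Also $|x_n-x_j|_\infty\le r_j/3$. Define $\vartheta$ on $B_0$ by
\[
\vartheta(y)=\alpha_{d_j}\Big(\frac{y-x_{j-1}}{r_{j-1}}\Big)\text{ on }B_{j-1}\setminus B_j,\qquad\vartheta(y)=\alpha(y-x_n)\text{ on }B_n,
\]
with $\vartheta(x_n)=0$. Near $\partial B_j$ we have $\vartheta(y)=\alpha(y-x_j)$. So $\vartheta$ is smooth except for one vortex at $x_n$, and $|\nabla^i\vartheta(y)|\le C|y-x_n|^{-i}$ for $i=1,2$. By (\ref{energy}),
\[
\int_{B_{j-1}\setminus B_j}K'(\nabla\vartheta)\le2\pi\sqrt{\det K'}\,\ln M+C.
\]

Perform this construction twice, with separate digits. Use $x_0=(2r_0,0)$ the first time, and use $x_0=(-2r_0,0)$ and the opposite sign the second time. The two boundary functions have degrees $1$ and $-1$. They therefore extend to a smooth circle-valued function on the rest of the plane which vanishes outside $\Lambda_{4r_0}$. We take the extension to be a dilation by $r_0$ of one fixed function, so that it contributes at most $C$ to $\int K'(\nabla\vartheta)$. We have now defined a function $\vartheta^\omega$ for every $\omega\in D^{2n}$, listing first the digits of one vortex and then those of the other.

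\smallskip
\emph{The cost.} Apply Lemma~\ref{cost}. Cells within a bounded distance of a vortex contribute $O(1)$. On the other cells, use Lemma~\ref{taylor}(a) with $\delta$ a constant multiple of the inverse distance to the nearer vortex. The errors are summable, and so
\begin{equation}\label{costbd}
\Ent_\ell(\vartheta^\omega)+\Ent_\ell(-\vartheta^\omega)\le2n\big(2\pi\sqrt{\det K'}\,\ln M+C\big)+O(1),
\end{equation}
where $O(1)$ does not depend on $n$ or $\omega$.

\smallskip
\emph{Locating the vortices.} Let $s'=e^{\vartheta^\omega X}s$. Consider the $j$th digit of the first vortex, and put $B=B_{j-1}$ and $L=2r_{j-1}$. The earlier digits determine $B$ and the values of $\vartheta^\omega$ on $\partial B$. From them and the skeleton spins of $s'$, we can recover $s$ on $\partial B$, and so we can compute
\[
Z=\frac1L\Big(\sum_{b\subset B}J_b(s')-J_B(s)\Big).
\]
By Lemma~\ref{response},
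\[
Z=Y_B(s)+\frac1L\,k_\ell\int_B\nabla\vartheta^\omega+o(1)
\]
in $L^1(\nu)$ as $L\to\infty$, uniformly in $n$ and $\omega$.

To evaluate the integral, let $v=\nabla\vartheta^\omega-\nabla\alpha(\cdot-x_{j-1})$ on $B$. This vector field is integrable and vanishes near $\partial B$, and $\partial_1v_2-\partial_2v_1=2\pi(\delta_{x_n}-\delta_{x_{j-1}})$ as distributions. Testing against the coordinate functions gives $\int_Bv=2\pi(x_n-x_{j-1})^\perp$. Since $\nabla\alpha$ is odd, it follows that
\[
\frac1L\int_B\nabla\vartheta^\omega=\pi u^\perp,\qquad u=\frac{x_n-x_{j-1}}{r_{j-1}}\in V,\qquad|u-d_j|_\infty\le\frac1{3M}.
\]
As $\pi|u|\le2$, Lemma~\ref{goodscale} now gives
\[
\mathbb E|Z-\pi Ku^\perp|\le\sqrt\epsilon+2\epsilon+o(1).
\]

Let $u'\in V$ minimize $|Z-\pi Ku'^\perp|$, and guess the digit nearest to $u'$. If $|Z-\pi Ku^\perp|<c/(2M)$, then $|u-u'|_\infty<1/(6M)$, and the guess is correct. We chose $\epsilon$ small in terms of $c$, $q$ and $M$. By Markov's inequality, the guess is thus correct with probability at least $q$ once $L$ exceeds a threshold independent of $n$. This covers all $j\le n-n_0$, with $n_0$ independent of $n$. After the appropriate change of sign, the same argument applies to the second vortex and to the family $-\vartheta^\omega$.

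\smallskip
\emph{Comparison.} Apply Lemma~\ref{count} to both families and add. By (\ref{costbd}),
\[
4(n-n_0)(q\ln|D|-\ln2)\le2n\big(2\pi\sqrt{\det K'}\,\ln M+C\big)+O(1).
\]
Letting $n\to\infty$ gives
\[
q\dim V\,\ln(M/2)-\ln2\le\pi\sqrt{\det K'}\,\ln M+C.
\]
This inequality no longer involves $\epsilon$ or $\ell$. Letting $M\to\infty$ and then $q\to1$ proves (\ref{goal}).
\end{proof}

Corollary~\ref{dichotomy} follows from Theorem~\ref{mainthm} and Proposition~\ref{zero}.

For the non-abelian case, choose a basis $X_1,X_2,X_3$ of $\mathfrak{su}(2)$ with $[X_1,X_2]=2X_3$ and cyclically, and declare it orthonormal. Then $\exp(2\pi X_i)=1$, and $\Ad_{\exp(tX_i)}$ is the rotation through $2t$ about $X_i$.

\begin{proposition}\label{su2}
If $SU(2)$ is a symmetry group, then every ergodic Gibbs state has zero stiffness along $X_3$.
\end{proposition}

\begin{proof}
Suppose not. Since $K\ge0$, we may assume after exchanging the axes that $\kappa=K(e_1)>0$. Put $A=(X_3,0)$.

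\smallskip
\emph{The defect.} Choose a nonzero smooth real function $v$, supported in the interior of $\Lambda_1$ and even in $y_2$, with $|\partial_1v|\le1$. Put $u=\partial_1v$ and $\gamma=\exp(uX_1)\exp(vX_2)$. Then
\[
\langle X_3,(\partial_i\gamma)\gamma^{-1}\rangle=\sin(2u)\,\partial_iv.
\]
For $i=1$, the integral of this function is a constant $c_0>0$. For $i=2$, it is zero by parity.

Fix an integer $n$. Let $\epsilon$ be small in terms of $n$ and $c_0\kappa$, and take $\ell$ and $\nu$ from Lemma~\ref{goodscale}. Let $B^1,\dots,B^n$ be disjoint translates of $\Lambda_r$ made of cells, where $r$ is large, and put $L=2r$. Let $g^j$ be the corresponding translate of $\gamma(\cdot/r)$, which equals $1$ off the interior of $B^j$.

\smallskip
\emph{The cost.} We use Lemma~\ref{cost} at scale $1$. On a plaquette $P$ with corner $y$, write $g^j(x)=g^j(y)e^{w_x}$, where $w_x=O(1/r)$, and expand $\nu(\Phi_P\circ g^j-\Phi_P)$ in the $w_x$. For each $x$, the first-order term is an $\Ad$-invariant linear function of $w_x\in\mathfrak{su}(2)$, because $\Phi$ and $\nu$ are invariant. It therefore vanishes. The remainder is $O(r^{-2})$, and there are $4r^2$ plaquettes in $B^j$. Hence
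\[
\Ent_1(g^j)\le C_1,
\]
where $C_1$ depends only on $\Phi$ and $\gamma$.

\smallskip
\emph{Locating the defect.} Let $Y_j$ be the first coordinate of $Y_{B^j}$. The field $g^j$ changes neither $J_{B^j}$ nor any $Y_i$ with $i\ne j$. Every invariant bilinear form on $\mathfrak{su}(2)$ is a multiple of the inner product, so
\[
k_\ell[A,(A_1',A_2')]=(k_\ell)_{11}\langle X_3,A_1'\rangle+(k_\ell)_{12}\langle X_3,A_2'\rangle.
\]
Lemma~\ref{response} therefore gives
\begin{equation}\label{shift}
Y_j(g^js)=Y_j(s)+W_j(s)+\tfrac12c_0(k_\ell)_{11}+o(1)
\end{equation}
in $L^1(\nu)$ as $r\to\infty$, where $(k_\ell)_{11}\ge\kappa$ and
\[
W_j(s)=\frac1L\sum_{b\subset B^j}J_b(s)\big[\Ad_{g^j(y_b)}^{-1}A-A\big].
\]

Let $h_0=1$, and let $h_i=\exp(\pi X_i/2)$ for $i=1,2,3$. Then $\sum_{i=0}^3\Ad_{h_i}^{-1}=0$, so (\ref{equiv}) gives $\sum_iW_j(h_is)=0$ for every $s$. At least one of these four terms is nonnegative. Since $\nu$ is invariant, $\nu(W_j\ge0)\ge1/4$.

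Now choose $j$ uniformly, and guess it by the index $i$ for which $Y_i(g^js)$ is largest. The guess is correct if $W_j(s)\ge0$ and if all $|Y_i(s)|$ and the error in (\ref{shift}) are less than $c_0\kappa/8$. By Chebyshev's inequality, this has probability at least
\[
\frac14-\frac{64n\epsilon}{(c_0\kappa)^2}-o(1),
\]
which exceeds $1/5$ for small $\epsilon$ and large $r$. Lemma~\ref{count}, at scale $1$ and with a single digit, gives $\frac15\ln n-\ln2\le C_1$. Since $n$ was arbitrary, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm2}]
The group $[G,G]$ is compact, connected and semisimple. Each of its simple roots gives a homomorphism $SU(2)\to G$, and the images of $X_3$ under these homomorphisms form a basis $H_1,\dots,H_m$ of the Lie algebra of a maximal torus. Through each homomorphism, $SU(2)$ is a symmetry group. By Propositions~\ref{su2} and \ref{zero}, the required estimate holds for $e^{tH_i}$, uniformly in $t$. Every $h\in[G,G]$ is conjugate to a product $e^{t_1H_1}\cdots e^{t_mH_m}$. Since $\Delta_{r,R}$ is subadditive and invariant under conjugation, the estimate holds for $h$.
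\end{proof}

\section{Examples}\label{examples}

Theorem~\ref{mainthm2} applies directly to the $\mathbb{RP}^{N-1}$ models for $N\ge3$, to the $\mathbb{CP}^{N-1}$ and $SU(N)$ principal chiral models for $N\ge2$, and to frustrated Heisenberg magnets. Theorem~\ref{mainthm} applies to easy-plane magnets, to rotators with competing or many-body interactions, and to films of any fixed thickness. We now treat ferromagnets, for which a cluster representation gives more.

\begin{example}\label{ferro}
Let $\Omega=S^{N-1}$ with the uniform measure, and let $G=SO(N)$. An \textbf{$O(N)$ ferromagnet} has energy $-\sum_{\{x,y\}}U_{x-y}(s_x\cdot s_y)$. Here the $U_z=U_{-z}$ are nondecreasing $C^3$ functions, all but finitely many of which vanish. The XY model is the case $N=2$, with $U_z(t)=\beta t$ for nearest neighbors.
\end{example}

We use Wolff's embedding \cite{wolff} and the Edwards--Sokal coupling \cite{ES}, on a finite torus. Let $\sigma_x$ be the sign of the first coordinate $s_x^1$, and call the remaining data $(|s_x^1|,s_x^2,\dots,s_x^N)$ the amplitudes. Given the amplitudes, $U_{x-y}(s_x\cdot s_y)$ takes a value $U^+$ if $\sigma_x=\sigma_y$ and a value $U^-\le U^+$ otherwise. Given the spins, open each bond $\{x,y\}$ with $\sigma_x=\sigma_y$ independently with probability $1-e^{U^--U^+}$. Given the amplitudes and the open bonds, the clusters then have independent uniform signs. In particular,
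\begin{equation}\label{FK}
\langle s_x\cdot s_y\rangle=N\,\mathbb E\big(|s_x^1||s_y^1|\mathbf 1_{x\leftrightarrow y}\big).
\end{equation}

\begin{lemma}\label{expdecay}
Let $N\ge2$, and let $h$ be the half-turn in the first two coordinates. If an $O(N)$ ferromagnet has $\Delta_{1,R}(h)=O(R^{-3})$, then it satisfies the conclusion of Corollary~\ref{ONcor}.
\end{lemma}

\begin{proof}
Let $\rho$ be the range of the interaction, measure distances in the maximum norm, and take $R\ge\rho$ large. The torus is assumed large compared with $R$. Since $h$ reverses $\sigma_x$, the conditional mean of $\sigma_x$, given the spins outside $x+\Lambda_R$, is $O(R^{-3})$.

Let $\mathcal G_x$ be generated by the bonds with both endpoints outside $x+\Lambda_R$. These bonds are independent of the spins inside, given the spins outside. So for $y\notin x+\Lambda_R$,
\[
\mathbb P(x\leftrightarrow y\mid\mathcal G_x)=\mathbb E(\sigma_x\sigma_y\mid\mathcal G_x)=O(R^{-3}).
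\]
Let $E_x$ be the event that $x$ is connected to a site outside $x+\Lambda_R$. Summing over the $O(R)$ sites within distance $\rho$ of this square gives $\mathbb P(E_x\mid\mathcal G_x)=O(R^{-2})$. Moreover, $E_{x'}\in\mathcal G_x$ whenever $|x-x'|>4R$.

Suppose that an open path joins $x$ to $y$, and put $m=\lfloor|x-y|/5R\rfloor$. Let $x_0=x$, and let $x_{i+1}$ be the site following the last visit of the path to $x_i+\Lambda_{4R}$. The sites $x_0,\dots,x_{m-1}$ are more than $4R$ apart, and all the events $E_{x_i}$ occur. There are $O(R)$ possibilities for each $x_{i+1}$ given $x_i$. Hence $\mathbb P(x\leftrightarrow y)\le(C/R)^m$, with $C$ independent of $R$. Fix $R>2C$ and use (\ref{FK}).
\end{proof}

For $N\ge3$, the group $SO(N)$ equals its commutator subgroup. Corollary~\ref{ONcor} therefore follows from Theorem~\ref{mainthm2} and Lemma~\ref{expdecay}.

\begin{proof}[Proof of Corollary~\ref{XYcor}]
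We share each edge equally between its two plaquettes. Let $\mu$ be the unique translation-invariant Gibbs state. It is ergodic, and it is the limit of the torus measures. If $K=0$, then Proposition~\ref{zero} and Lemma~\ref{expdecay} give exponential decay, and so $\beta<\beta_c$. Thus $K\ne0$ for $\beta\ge\beta_c$, and Theorem~\ref{mainthm} gives $K\ge2/\pi$.

Now let $\beta<\beta_c$. Each spin is uniform on the circle, so (\ref{FK}) gives
\[
\mathbb P(x\leftrightarrow y)\le2\eta+\eta^{-2}\langle s_x\cdot s_y\rangle\qquad\text{for every }\eta>0.
\]
Connection probabilities therefore decay exponentially in the limit of large tori. Write $s_x=(\cos\theta_x,\sin\theta_x)$, and let $j_e=\beta\sin(\theta_y-\theta_x)$ for an edge $e=(x,y)$ pointing right or up. Flipping the clusters which meet $e$ reverses $j_e$. By the Cauchy--Schwarz inequality, every continuous local function $\psi$ of spins at distance at least $d$ from $e$ satisfies
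\begin{equation}\label{mix}
|\mu(j_e\psi)|\le Ce^{-cd}\|\psi\|_{L^2(\mu)}.
\end{equation}
In particular, the correlations of the $j_e$ are summable. Let $\chi=\sum_{e'}\mu(j_ej_{e'})$, where $e$ is a fixed horizontal edge and $e'$ ranges over horizontal edges.

At scale $1$ we have $k_1=\beta\mu(\cos(\theta_y-\theta_x))$ for neighbors $x,y$. If $f$ has finite support, then the free energy of a large square is unchanged by $e^{tfX}$. Lemma~\ref{divide} therefore gives
\[
\mu\Big(\Big(\sum_ej_e\nabla_ef\Big)^2\Big)=k_1\sum_e(\nabla_ef)^2.
\]
Take $f=\phi(\cdot/r)$ with $\phi$ smooth, radial and compactly supported, and let $r\to\infty$. Summability and lattice symmetry give $\chi=k_1$.

Let $B=[0,L]^2$. Let $S$ and $J$ be the first coordinates of $\sum_{P\subset B}J_P$ and of $J_B$. Then $S$ is the sum of $j_e$ over the horizontal edges of $B$, with weight $1/2$ on the boundary, and so $\mu(S^2)=(\chi+o(1))L^2$. Also $J$ is the conditional mean of $S$ given the boundary spins, so $\mu(J^2)=\mu(JS)$.

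The part of $S$ from edges within $\sqrt L$ of $\partial B$ has $L^2$ norm $O(L^{3/4})$, by summability. By (\ref{mix}), the other edges contribute $o(1)\|J\|_2$ to $\mu(JS)$. Hence $\|J\|_2=O(L^{3/4})$. Finally, (\ref{defect}) gives
\[
k_L=k_1-L^{-2}\big(\mu(S^2)-\mu(J^2)\big)\longrightarrow k_1-\chi=0.\qedhere
\]
\end{proof}

\end{document}
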